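\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{The Chern numbers of surfaces of general type with negative $c_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all invariants $(K^2,\chi)$ of minimal surfaces of general type
with $c_2<0$. They are the pairs of positive integers with $K^2>12\chi$ for which
$32\chi-K^2$ lies in the semigroup generated by $6,11,27$, and twelve further
pairs. In each fixed characteristic $p$ we show that the pairs with $c_2<0$ allowed by the
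optimal inequality $\chi\ge\kappa_pK^2$ all occur, except on finitely many
lines parallel to the boundary. For $p\le5$ we determine the pairs that occur
explicitly, up to a finite set.
\end{abstract}
\maketitle

\section{Introduction}
The basic invariants of a minimal surface $X$ of general type are $K^2=c_1^2$
and $\chi=\chi(\cO_X)$. They determine $c_2$ through Noether's formula
$12\chi=K^2+c_2$, and the geography problem asks for their possible values. Over
$\mathbb C$ one always has $c_2>0$. Raynaud's surfaces \cite{Ra} show that this
fails in characteristic $p$, so one part of the problem has no complex counterpart.
Call a pair of integers $(K^2,\chi)$ \emph{negative} if $K^2>0$ and $K^2>12\chi$.

\begin{Que}\label{question}
Which negative pairs occur as the invariants of a minimal surface of general
type? Which occur in a given characteristic?
\end{Que}

Earlier work concerns the edge of this region, that is, the largest number
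$\kappa_p$ with $\chi\ge\kappa_pK^2$ in characteristic $p$.
Shepherd-Barron \cite{SB} proved that surfaces with $c_2<0$ are fibred by singular
rational curves. Gu \cite{Gu} proved that $\kappa_p>0$ for $p\ge3$, that
$\kappa_p>(p-7)/12(p-3)$ for $p\ge7$, and that $\kappa_5=1/32$. He conjectured that
Raynaud's surfaces attain $\kappa_p$ for $p\ge5$. Gu, Sun and Zhou \cite{GSZ} proved
$K^2\le32\chi$ for all $p$, described the case of equality, and obtained the
conjectured bound when the Albanese fibration is hyperelliptic. See \cite{Li} for
another example with $c_2<0$, and \cite{Ur} for the slopes with $c_2>0$.

We describe the whole region. Measure the distance from its edge by
\begin{gather*}
\delta_2=32\chi-K^2,\qquad \delta_3=22\chi-K^2,\\
\delta_p=(3p^2-8p-3)\chi-\tfrac14(p^2-4p-1)K^2\quad(p\ge5).
\end{gather*}
Write $\langle a,b,\dots\rangle$ for the set of combinations of $a,b,\dots$ with
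non-negative integer coefficients.

\begin{Thm}[Main Theorem]\label{main}
Let $p$ be a prime.
\begin{enumerate}
\item Every negative pair that occurs in characteristic $p$ has $\delta_p\ge0$.
\item There is a set $\Lambda_p\subset\mathbb Z_{\ge0}$ with finite complement such
that, with finitely many exceptions, a negative pair occurs in characteristic $p$
if and only if $\delta_p\in\Lambda_p$.
\item We have
\[\Lambda_2=\langle6,11,27\rangle,\qquad\Lambda_3=\langle6,7,11\rangle,\qquad
\Lambda_5=\langle11,12,18\rangle,\]
and for these primes every negative pair with $\delta_p\in\Lambda_p$ occurs.
\item If $p\ge7$, every negative pair with $\delta_p=0$ or $\delta_p\ge p^4$ occurs.
None occurs with $0<\delta_p<(3p+1)(p-3)/12$ and $4\nmid\delta_p$.
\end{enumerate}
\end{Thm}

Applying this to the multiples of a given pair, we obtain all slopes, including
the extreme one that Gu predicted.

\begin{Cor}
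We have $\kappa_2=1/32$, $\kappa_3=1/22$, and
$\kappa_p=\frac{p^2-4p-1}{4(3p^2-8p-3)}$ for $p\ge5$. The ratios $\chi/K^2$ of
minimal surfaces of general type with $c_2<0$ in characteristic $p$ are exactly the
rational numbers in $[\kappa_p,1/12)$.
\end{Cor}

The first half of Question~\ref{question} has a complete answer.

\begin{Thm}\label{all}
A negative pair $(K^2,\chi)$ occurs over some algebraically closed field if and
only if $32\chi-K^2\in\langle6,11,27\rangle$ or it is one of these twelve pairs:
\[\begin{array}{c|l}
\chi&K^2\\\hline
1&13,\ 16,\ 17,\ 22\\
2&27,\ 32,\ 33,\ 38,\ 39,\ 44\\
3&53,\ 59
\end{array}\]
\end{Thm}

\begin{Rem}
Exceptions in Theorem~\ref{main}(2) do exist; Subsection~\ref{sporadic} gives three
for $p=2$. We do not list them prime by prime. For $p\ge7$ we do not compute
$\Lambda_p$, but only an explicit cofinite subsemigroup of it. The obstacle is that
fibres of genus $(p-1)/2$ need not be hyperelliptic \cite{St}.
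\end{Rem}

Here is the idea. Near the edge of the region the fibre genus is as small as
possible, and $\delta_p$ is a sum of contributions from degenerate fibres. The gaps
come from restrictions on these fibres. To fill in the other values we glue
explicit fibrations along fibres defined by monomial equations.

Section 2 contains the local calculations and the gluing lemma. Section 3
constructs the surfaces. Section 4 proves the restrictions, which completes
Theorem~\ref{all} and the cases $p\le5$. Section 5 treats $p\ge7$ by a wild base
change. A lemma on a singularity in characteristic $2$ is proved in the appendix.

\begin{Rem}[Conventions]
The ground field $k$ is algebraically closed of characteristic $p$. By spreading
out and specializing, a pair that occurs over one such field occurs over
$\overline{\mathbb F}_p$, so we may enlarge $k$ freely. At a point $c$ of a smooth
curve, $t$ is a parameter, $\cO=k[[t]]$, and $v$ is the valuation. Section numbers of
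\cite{Gu} refer to the arXiv version.
\end{Rem}

\section{Preliminaries}
\subsection{Cuspidal fibrations}
Let $f:X\to C$ be a relatively minimal fibration whose fibre $F$ has arithmetic genus
$g\ge2$. We call it \emph{cuspidal} if the geometric generic fibre is an integral
rational curve with unibranch singularities. Put $q=g(C)$. Let $r_c+1$ be the number
of components of the fibre over $c$, and let $r=\sum r_c$. We use the following
known results.

\begin{Thm}\label{known}
\begin{enumerate}
\item \cite[Theorem 6]{SB} The Albanese map of a minimal surface of general type
with $c_2<0$ induces a cuspidal fibration with $q\ge2$.
\item \cite[\S3]{GSZ} Such a surface has $\chi>0$. If $g\ge3$, then $K^2\le18\chi$,
with equality only if $c_2=-4(q-1)$.
\item \cite[\S\S2.1, 4]{Gu} A cuspidal fibration satisfies $(p-1)\mid2g$ and
\begin{equation}\label{c2}
c_2(X)=-4(q-1)+r.
\end{equation}
\end{enumerate}
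\end{Thm}

Conversely, for a cuspidal fibration with $q\ge2$ all rational curves are vertical.
So $X$ is minimal and not ruled, $K_X$ is nef, and $X$ is of general type once $K^2>0$.

Contracting the $(-2)$-curves in the fibres gives the \emph{canonical model}, which
has rational double points. The following criterion holds because its hypothesis excludes $A_1$ and $A_2$.
\begin{itemize}
\item[($*$)] If some variable $z$ is absent from the quadratic part of the equation of a
rational double point, and $z^3$ does not appear, then its minimal resolution has at least
three exceptional curves.
\end{itemize}

\subsection{Fibrations of genus two}
Over $\mathbb C$ the next lemma is well known; see \cite{Ho,CP}. We give a proof that works in any
characteristic. Put $E=f_*\omega_{X/C}$.

\begin{Lem}\label{model}
If $g=2$, the canonical model over $\cO$ is defined in $\PP(1,1,2,3)$ by
\begin{equation}\label{ci}
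Q(x_0,x_1)=t^{s_c}y,\qquad z^2+zG_3(x_0,x_1,y)=G_6(x_0,x_1,y),
\end{equation}
where $s_c$ is the length at $c$ of the cokernel of $\Sym^2E\to f_*\omega_{X/C}^2$.
If $s_c>0$, then $Q\not\equiv0\bmod t$ and the coefficient of $y^3$ in $G_6$ is a unit.
\end{Lem}
\begin{proof}
The fibre $F$ is not multiple, since $F=2D$ would give $K\cdot D+D^2=1$. So the
pluricanonical direct images commute with base change, and
$R=\bigoplus H^0(F,nK)$ has Hilbert series $(1+T^3)/(1-T)^2$. For $0<B\le F$ the
number $K\cdot B-B^2$ is even and positive, so $2K\cdot B\ge2p_a(B)$. By
\cite[Theorem 1.1]{CFHR}, $|2K|$ and $|3K|$ are therefore free on $F$. The ring $R$ is
Gorenstein, being the section ring of the ample dualizing sheaf of the fibre
$\bar F$ of the canonical model.

Suppose that $\Sym^2R_1\to R_2$ has rank at most one. Its kernel then contains a
square, so $\bar F=2D$. Moreover every element of $R_1$ is a zero divisor, so a basis $x_0,x_1$ of $E$
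vanishes along $D$. Each non-trivial $k$-linear combination vanishes to order exactly
one, so $x_0/x_1$ is not constant on $D$. The sections $x_ix_j/t$ therefore give a
basis of $R_2$ and have no common zero. This makes $D$ Cartier and $F$ multiple, which is absurd.

So the rank is at least two. For a general linear form $l$ on $R_2$, the form
$l(xx')$ on $R_1$ is then non-degenerate, and $\ker l$ has no base point. The
Gorenstein Artin ring $A=R/(\ker l)$ has Hilbert function $1,2,1,1,2,1$, and duality
gives $A_1A_1=A_2$, $A_1A_3=A_4$ and $A_2A_3=A_5$. Hence $R$ is generated by four elements of degrees
$1,1,2,3$. Being Gorenstein of codimension two, it is a complete intersection, of
degrees $2$ and $6$. Lift the equations by flatness. The coefficient of $y$ in
the first is non-zero because the generic fibre is geometrically integral. The coefficients of $z^2$, and of $y^3$
if $s_c>0$, are units because $|2K|$ and $|3K|$ are free.
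\end{proof}

Conversely, by adjunction, a surface of this form with only rational double
points is a canonical model. We call $(r_c,s_c)$ the \emph{type} of the fibre.

If $s_c>0$, the fibre has one point with $x_0=x_1=0$, its \emph{vertex}. There we
use the chart $y=z$ and solve the second equation for $y$. When $G_3=0$, the germ is
\begin{equation}\label{vertex}
Q(x_0,x_1)=t^{s_c}U,
\end{equation}
where $U\in\cO[[x_0,x_1]]$ is a unit with only monomials of even degree.

Put $s=\sum s_c$. We have $\deg E=\chi-(q-1)$ and
$\deg f_*\omega_{X/C}^n=\binom n2K_{X/C}^2+\deg E$, so $K_{X/C}^2=2\deg E+s$.
For a cuspidal fibration, \eqref{c2} and Noether's formula now give
\begin{equation}\label{g2}
10\chi=2(q-1)+r+s,\qquad \delta_2=3r+2s.
\end{equation}

\subsection{The curves $y^2=x^p-h$}\label{hyp}
Let $p\ge5$, $g=(p-1)/2$ and $N=g^2-g-1$. Then $\delta_p=4p\chi+Nc_2$. The number $N$ is odd
and $N\equiv-g^2\bmod p$.

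By \cite[\S5]{Gu}, a hyperelliptic cuspidal fibration of genus $g$ has generic fibre
$y^2=x^p-h$ with $h\in k(C)$ and $dh\ne0$. (A scalar factor on the right is absorbed by scaling $x$.)
Call $m_c=1+\ord_c dh$ the \emph{exponent} at $c$. It is prime to $p$. After
translating $x$ and choosing $t$, the local equation is $y^2=x^p-t^{m_c}$. The curve
determines $h$ up to $h\mapsto u^{2p}h+u_1^p$, so it determines $m_c$ modulo $2p$.

Let $[n]\in[0,2p)$ be the residue of $n$ modulo $2p$, and let $\ell$ denote the length of the
Hirzebruch--Jung continued fraction. Put
\[\sigma(m)=\sum_{j=1,3,\dots,p-2}([mj]-j).\]
For even $m$, define $0<a,b<p$ by $am\equiv-1$ and $b\equiv-2a\bmod p$, and put
\[\rho(m)=2\ell(p/a)+\ell(p/b)-\lfloor p/2a\rfloor.\]
For odd $m$, define $0<b<2p$ and $0<a<p$ by $bm\equiv1\bmod2p$ and
$2a\equiv-b\bmod p$, and put
\[\rho(m)=\ell(p/a)+\ell(2p/b)+
\begin{cases}1,&b>p,\\-1-\lfloor a/b\rfloor-\lfloor b/4a\rfloor,&b<p.\end{cases}\]
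Finally put $\delta(m)=2\sigma(m)+N\rho(m)$. Note that $\sigma(1)=\rho(1)=0$.

\begin{Prop}\label{local}
For the fibration $y^2=x^p-h$ we have $r_c=\rho(m_c)$ and $\delta_p=\sum_c\delta(m_c)$.
\end{Prop}
\begin{proof}
We use toric resolution, as in \cite{Kh}. The polynomial $y^2-x^p+t^m$ and its three
binomial parts define smooth hypersurfaces in the torus. Take the normal fan of its Newton polyhedron in the half space $v(t)\ge0$, and
subdivide it regularly, minimally on the three cones dual to the edges of the Newton triangle. This gives a regular model
transversal to the toric boundary. Its fibre is a star. The centre corresponds to
the ray $(v(t),v(x),v(y))=(2p,2m,pm)$. The arms come from the cones joining this ray to
$(0,1,0)$, $(0,0,1)$ and $(0,-2,-p)$. The multiplicity of each curve is $v(t)$.

For even $m$ the centre has multiplicity $p$. The three cones give two chains, no chain
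and one chain, of types $p/a,p/a,p/b$, which start with multiplicities $a,a,b$. The
centre is a $(-1)$-curve exactly when $2a<p$. One then contracts the curves of multiplicity
$p-2ai$ for $0\le i<\lfloor p/2a\rfloor$, along the last arm.

For odd $m$ the centre has multiplicity $2p$. The chains have types $p/a,2,2p/b$ and
start with multiplicities $2a,p,b$. The model is minimal if $b>p$. Otherwise we
contract the centre and the second arm. The first curves of the other arms then have squares
$-\lceil b/a\rceil$ and $-\lceil4a/b\rceil$, and
$\lfloor a/b\rfloor+\lfloor b/4a\rfloor$ more contractions follow. This proves
$r_c=\rho(m_c)$.

The model is $\mathbb G_m$-equivariant, and the forms $t^ex^{i-1}dx/y$ with $1\le i\le g$ have
distinct weights. So $f_*\omega_{X/C}$ is locally spanned by such forms. By adjunction, the order of
$dt\wedge t^ex^{i-1}dx/y$ along a toric divisor is
$v(t^{e+1}x^iy)-v(y^2-x^p+t^m)-1$. This order plus one is linear on each of the three
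cones and positive on their horizontal rays. So only the centre imposes a
condition, namely $e\ge\lfloor mj/2p\rfloor$ with $j=p-2i$.

The wedge product of the forms $x^{i-1}dx/y$ is unchanged by translations of $x$. Since $\sum j=g^2$,
\[\chi-(g-1)(q-1)=-\sum_{c,j}\Big\lfloor\frac{m_cj}{2p}\Big\rfloor
=\frac1{2p}\sum_c\big(\sigma(m_c)-(m_c-1)g^2\big).\]
Now $\sum(m_c-1)=2q-2$ gives $4p\chi=4N(q-1)+2\sum\sigma(m_c)$. Conclude by \eqref{c2}.
\end{proof}

\subsection{Gluing}
Let $Y(t)$ be a curve over $k((t))$ of one of the forms
\[y^2=x^p-t^m,\quad y^2=t^ix^6+t^j,\quad y^2=x^5+t^mx,\quad y^3=x^4+t^m.\]
For a non-zero constant $a$, rescaling $x$ and $y$ gives $Y(at)\simeq Y(t)$. Two points on the
bases of fibrations are \emph{opposite} if, for suitable parameters, the generic fibres there become
$Y(t)$ and $Y(t^{-1})$.

The next lemma applies the usual smoothing of nodes by
patching \cite{HS,FP}. For the related degenerations of Tango structures, see \cite{Wa}.

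\begin{Lem}\label{glue}
Take finitely many cuspidal fibrations $X_i\to C_i$ of the same genus, and disjoint
pairs of opposite points on $\coprod C_i$. Suppose that identifying the paired points
gives a connected nodal curve $C_0$.

Then over some algebraically closed $k'\supset k$
there is a cuspidal fibration with $q=p_a(C_0)$ and the following property. Its fibres, with their formal
neighbourhoods, are those of the $X_i$ over a set of $k'$-points. This set contains
each unpaired $k$-point once and no paired point.
\end{Lem}
\begin{proof}
Let $k'$ be the completed algebraic closure of $k((\epsilon))$. Remove from the
rigid curves $C_{i,k'}$ the disc $|t|<|\epsilon|^2$ around each paired point. For
each pair, with parameters $t,t'$, identify the annuli
$|\epsilon|^2\le|t|,|t'|\le|\epsilon|$ by $tt'=\epsilon^3$. The result is the
generic fibre of a formal smoothing of $C_0$, so it is a smooth projective curve of
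genus $p_a(C_0)$.

Elements of $k((t))$ converge on the annulus. There the two families
are $Y(t)$ and $Y(\epsilon^{-3}t)$, which are isomorphic. So the canonical models
glue, together with their relative pluricanonical embeddings. The result is algebraic by
rigid GAGA. Take its minimal resolution.
\end{proof}

The fibres over points that are not $k$-rational are geometric generic fibres, so they contribute nothing to
our formulas. We call the fibrations $X_i\to C_i$ \emph{blocks}.

\section{Examples}
\subsection{Examples in characteristic $p\ge5$}
We keep the notation of Subsection~\ref{hyp}.

\begin{Lem}\label{exact}
Let $q\ge1$, and let $m_1,\dots,m_n$ be prime to $p$ with
$\sum(m_i-1)\equiv2q-2\bmod2p$. Then there is a fibration $y^2=x^p-h$ over a curve
of genus $q$ whose exponents modulo $2p$ are $m_1,\dots,m_n$ at $n$ distinct points and $1$ elsewhere.
\end{Lem}
\begin{proof}
Since $\mathrm{Pic}^0(C)$ is $2$-divisible, replacing $h$ by $u^ph$ can change the parity
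of the exponents on any set of even size, without changing them modulo $p$.
So it is enough to prescribe the exponents modulo $p$. For the same reason, we may glue two points whose exponents
have sum $0$ modulo $p$. The glued fibration is again hyperelliptic. Write $m_i\equiv-b_i\bmod p$ with $0<b_i<p$. The
hypothesis becomes $p\mid2q-2+\sum(b_i+1)$.

\emph{The blocks.} Let $e_1,\dots,e_l$ be positive integers with sum $d<p$, and let $m,m'\le d$ satisfy
$m+m'=d+l$. We claim that there is a function of degree $d$ on $\PP^1$ with poles of orders
$e_i$, two further points of ramification indices $m,m'$, and no other ramification.

Join two vertices on the sphere by $l$ edges. Put $e_i-1$ pendant edges in the
$i$-th face, attaching $m-l$ in all to the first vertex and $m'-l$ to the second. By Riemann's existence theorem, this
bipartite graph defines the required cover over $\mathbb C$. Its monodromy group has order
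prime to $p$, so the cover exists over $k$ \cite[XIII, 2.12]{SGA}. Its exponents are
$-e_1,\dots,-e_l,m,m'$.

\emph{Genus one.} We may assume $n\ge1$, by marking a point of exponent $1$, and we use induction on $n$. If $\sum b_i<p$, then
$\sum(b_i+1)=p$ and $n\le g$. Take the block with poles of orders $b_i$ and with $(m,m')=(g,g+1)$,
and glue these last two points to each other.

Otherwise renumber so that $b_1,\dots,b_j$ is a minimal subfamily with sum at
least $p$. Then $j\ge2$. Put $d=b_2+\dots+b_j$, $m=p-b_1$ and $m'=d+j-1-m$. We have $m\le d$, and minimality
gives $d<p$ and $j-1\le m$. So there is a block with exponents
$-b_1,\dots,-b_j,m'$ modulo $p$. Since $m'+1=\sum_{i\le j}(b_i+1)-p$, induction
applies to the shorter list $m',b_{j+1},\dots,b_n$. Glue the block to the point of exponent $-m'$.

\emph{Higher genus.} Add $q-1$ points with $b_i=1$ and apply the case of genus one.
At each added point, glue on a fibration over a curve of genus one with all exponents $1$.
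\end{proof}

Let $\Lambda_p^0$ be the semigroup generated by the $\delta(m)$ with $m$ odd and the
sums $\delta(m)+\delta(m')$ with $m,m'$ even.

\begin{Prop}\label{ex5}
A negative pair is realized by a fibration $y^2=x^p-h$ if and only if
$\delta_p\in\Lambda_p^0$. This semigroup contains all integers $\ge p^4$, and
$\Lambda_5^0=\langle11,12,18\rangle$.
\end{Prop}
\begin{proof}
Necessity follows from Proposition~\ref{local}, because $\sum(m_c-1)$ is even.
Conversely, let $4p\chi+Nc_2=\sum\delta(m_i)$ with $\sum(m_i-1)$ even. Then
\[N\Big(\sum\rho(m_i)-c_2\Big)=4p\chi-2\sum\sigma(m_i),\qquad
\sigma(m)\equiv(m-1)g^2\bmod2p.\]
Reducing modulo $4$ gives $\sum\rho(m_i)-c_2=4(q-1)$ for an integer $q\ge2$. Reducing modulo $p$
gives the hypothesis of Lemma~\ref{exact}. The resulting surface has the required
$c_2$ and $\delta_p$.

For $p=5$ and $m=2,3,4,6,7,8,9$, the values of $\delta(m)$ are
$12,24,6,30,11,24,36$. This gives $\Lambda_5^0$. For general $p$ the definitions give:
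\[\begin{array}{c|c|c|c|c}
m&(a,b)&\rho&\sigma&\delta(m)\\\hline
p-1&(1,p-2)&2&g&2(g^2-1)\\
g\ (g\text{ odd})&(1,p-2)&1&(g^2-1)/2&2g^2-g-2\\
3g+1\ (g\text{ even})&(1,p-2)&3&g^2/2+g&(4g+3)(g-1)\\
p+2\ (g\text{ even})&(g/2,g+1)&g/2+2&g^2&2g^2+N(g/2+2)
\end{array}\]
If $g$ is odd, $4(g^2-1)$ and $2g^2-g-2$ are coprime elements of $\Lambda_p^0$
smaller than $p^2$, which suffices. If $g$ is even, the first and third rows give
all multiples of $g-1$ from $(g-1)(4g+2)(4g+3)$ on. Also
$2\delta(p+2)\equiv-1\bmod(g-1)$. Hence $\Lambda_p^0$ contains every integer from
$(g-1)(4g+2)(4g+3)+(g-2)\delta(p+2)$ on, and this number is less than $p^4$.
\end{proof}

\subsection{Examples in characteristic $3$}
Consider $y^2=Ax^6+B$ and put $h=B/A$. A point with $3\nmid v(h)$ is an \emph{end}.
It is \emph{positive} if $v(h)\equiv1\bmod3$, and \emph{negative} otherwise. Its \emph{label}
$\tau\in(\mathbb Z/2)^2$ is $(v(A),v(B))$ if it is positive and $(v(B),v(A))$ if it is negative.

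Scaling and $x\mapsto1/x$ show that the label determines the local curve. Let $\tau^*$ be $\tau$ with
its entries exchanged. Ends with labels $\tau$ and $\tau^*$ are opposite. The label $(0,1)$ gives $y^2=x^6+t$, which has type $(1,0)$.

We use three blocks over $\PP^1$. In the first two, $h$ is prescribed only up to
cubes. Multiplying $A$ and $B$ by cubes, we can choose the parities of their
valuations freely, subject to an even sum for each. We take them even at the points not
mentioned. At those points $dh/h$ does not vanish, and the fibre has type $(0,0)$.

\smallskip
(I) Take $h=1-t^4$, with $v(A)$ and $v(B)$ odd at $0$. The model at $0$ is
$x_0^2+ux_1^2=ty$, $z^2=y^3-u^3tx_1^6$, with $u$ a unit. It is regular, of type $(1,1)$.
There are four positive ends and one negative end. Their labels are arbitrary
subject to $\tau_1+\dots+\tau_4+\tau_5^*=(1,1)$.

(II) Take $h=t(t-1)$. At $t=-1$ the model $y^2=(x^2-u)^3+u^3(t+1)^2$ has two $A_2$ points,
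so the type is $(4,0)$. There are three positive ends, with labels subject to
$\tau_1+\tau_2+\tau_3=0$.

(III) Take $y^2=(1+t^2)(x^6+t^3)+2(t^2+t^3)x^3$. With $t=u^2$, twice the right side is
$(1+u)^4(x+u)^6+(1-u)^4(x-u)^6$. So $t=1$ is an end with label $(0,0)$, and the fibres over
$t\ne0,1,\infty$ have type $(0,0)$. Substituting $x\mapsto t/x$ at $0$, or
$(t,x)\mapsto(1/t,1/x)$ at $\infty$, gives the model
\[x_0^2=ty,\qquad z^2=(1+t^2)(y^3+x_1^6)+2(1+t)x_0x_1^3y.\]
Its fibre is irreducible, and its singularities are two $A_1$ points. So both fibres have
type $(2,1)$.

\begin{Prop}\label{ex3}
Every negative pair with $\delta_3\in\langle6,7,11\rangle$ occurs in characteristic $3$.
\end{Prop}
\begin{proof}
Write $\delta_3=7a+11b+6e$. Negativity means $\delta_3<10\chi$, so $n=2\chi-a-b$ is
positive. Take $n,a,b$ blocks (I), (II), (III), and pair all but $2e$ of their
$5n+3a+b$ ends. View the blocks as vertices and the pairs as edges. The number of edges minus the number of vertices is
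\[q-1=\tfrac12(3n+a-b-2e)=3\chi-a-2b-e>0.\]
So we can choose a connected graph in which one block (I), the root, has a loop joining
two positive ends. (Reserve the loop, form a spanning tree, and then add the other edges.)

Label the unpaired ends $(0,1)$, and the ends of edges outside the tree $(0,0)$.
Working from the leaves to the root, label the tree edges by pairs $\tau,\tau^*$ so
that the condition at each block other than the root holds. The sum of all entries of all
labels is even, so the condition at the root holds or fails by $(1,1)$. In the latter
case relabel the loop $(0,1),(1,0)$.

Lemma~\ref{glue} now gives a fibration with $r=n+4a+4b+2e$ and $s=n+2b$. By \eqref{g2}
it has the required invariants.
\end{proof}

\subsection{Examples in characteristic $2$}
Consider $y^2=x^5+hx$. Scaling changes $h$ by eighth powers, and $x\mapsto1/x$ replaces
$h$ by $h^3$. Call a point a \emph{positive end} if $v(h)\equiv1,3\bmod8$, and a
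\emph{negative end} if $v(h)\equiv5,7\bmod8$. A positive and a negative end are
opposite. A positive end has the model $y^2=x^5+tx$, of type $(1,0)$. Where $h$ is a unit and
$dh$ does not vanish, the type is $(0,0)$.

We use the following blocks. Put $W=w^2+w$, and let $\alpha$ be a root of $w^6+w^5+1$.
The base is the $w$-line unless another curve is given.
\[\begin{array}{c|l|c}
&h&\text{positive, negative ends}\\\hline
M_0&1+1/u\ \text{ on }\ u^2+u=w^{11}&1,\ 1\\
M_1&(w^5+w^3+w^2+w+1)^4(w^{12}+w+1)&7,\ 5\\
M_2&(W+1)^4(W^5+1)/W&8,\ 4\\
M_3&(w^3+1)^4(w^{12}+w^4+w+1)&9,\ 3\\
M_4&w^8+1/W&10,\ 2\\
M'_0&1+1/u\ \text{ on }\ u^2+u=w^7&1,\ 1\\
M'_1&(w+\alpha)^4(w^4+1/W)&5,\ 3
\end{array}\]
In $M_1,M_2,M_3,M_1'$, the polynomial raised to the fourth power divides the numerator of
the other factor. In every case $dh/h$ vanishes only at $w=\infty$. We now find the type of the fibre
there. Squares may be dropped from the right side of an equation.

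For $M_i$, up to an eighth power, $h=1+t^8a$ with
$a=a_0+a_2t^2+a_3t^3+\cdots$ and $a_3\ne0$. Substituting $x=1+t^2X$ gives
$z^2=X^5+aX+(a-a_0)/t^2$. This model is regular, of type $(0,0)$.

For $M_i'$, up to an eighth power, $h=(1+at)^4(1+bt^6+t^7+\cdots)$, with $(a,b)=(0,0)$ or $(\alpha,1)$.
Substitute $x=(1+at)(1+t^2/x_0)$ and $x_0^2=ty$. Up to a square factor, the right side is
$t^3(1+at)(y+tx_0)(1+(b+t+\cdots)y^2)$. Dropping the square $t^3(y+by^3)$, we get
\[x_0^2=ty,\qquad z^2=(1+ab)y^3+ay+x_0(1+by^2)+t(\cdots)\]
in the chart $x_1=1$. The polynomials $1+by^2$ and $(1+ab)y^2+a$ have no common root.
So the only singular point lies over $y=0$, and eliminating $x_0$ shows that it is $A_3$. The type is $(3,1)$.

Our last block $L$, over the $t$-line, is
\[y^2=tQR,\qquad Q=x^2+t^2x+t+t^3,\quad R=x^4+t^2+t^5.\]
We have $\partial_x(tQR)=t^3R$. On $R=0$ we have $\partial_t(tQR)=t^5Q$ and
$Q^4=t^{12}(1+t)$. So the fibres over $t\ne0,1,\infty$ have type $(0,0)$.

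At $t=1$, moving the roots of $Q$ to $0$ and $\infty$ gives $y^2=x(ax^4+b)$ with $v(a)=0$ and
$v(b)=1$. This is a positive end. At $\infty$, put $u=1/t$ and $x=tX$. The equation becomes
$y^2=u(uX^2+X+1+u^2)(uX^4+1+u^3)$, and the same argument gives a negative end. At $0$
the model is
\[Q=t^3y,\qquad z^2=y(y^2+ty+x+1+t).\]
It has an irreducible fibre and is regular outside the vertex. By Lemma~\ref{app} its
type is $(7,3)$.

\begin{Prop}\label{ex2}
Every negative pair with $\delta_2\in\langle6,11,27\rangle$ occurs in characteristic $2$.
\end{Prop}
\begin{proof}
Write $\delta_2=27a+11b+6e$ with $a\le1$ and $b\le2$. From $\delta_2<20\chi$ we get
$n:=\chi-a-b\ge0$ and $6e<20n+9b$, hence $e\le4n+b$. Choose $a$ blocks $L$, $b$ blocks
$M_i'$ and $n$ blocks $M_i$, with indices $i$ adding up to $e$.

Every block has ends of both signs. Join the blocks in a cycle, and glue all remaining negative ends to
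positive ones. This leaves $2e$ positive ends. We get $2q-2=10n+6b-2e$, $r=7a+3b+2e$ and
$s=3a+b$. Apply \eqref{g2}.
\end{proof}

\subsection{Three sporadic examples}\label{sporadic}
\begin{Prop}\label{spor}
The pairs $(13,1)$, $(17,1)$ and $(39,2)$ occur in characteristic $2$.
\end{Prop}
\begin{proof}
\emph{The pair $(13,1)$.} Take $y^3=x^4+u$ over the elliptic curve $u^2+u=w^3$. The function $u$
ramifies at three points, where it equals $t^3$, $1+t^3$ and $t^{-3}$. Glue the last two.
We obtain $g=3$ and $q=2$. The only reducible fibre has the regular model
$Z(Y^3+Z^3)=tX^4$, so it consists of four concurrent lines $L_i$ with $L_i^2=-3$. Hence $c_2=-1$.

The gluing preserves the curve $\Gamma=\{y=0\}$ and the section $\Sigma$ at infinity.
They are disjoint smooth curves of genus $2$, and $K\sim\Gamma\sim4\Sigma$ on the
generic fibre. As $\Gamma\cdot L_i=K\cdot L_i=1$, we have $K\equiv\Gamma+nF$ for some $n$. Adjunction
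gives $K^2=6n+1$, $K\cdot\Sigma=n$ and $\Sigma^2=2-n$. Modulo $F$, the class
$K-4\Sigma$ is that of the line meeting $\Sigma$. So $-3=(K-4\Sigma)^2=33-18n$, whence $n=2$ and $K^2=13$.

\emph{The pairs $(22n-5,n)$ for $n=1,2$.} Take respectively
\[(A_1,A_2,D)=(x+1,\ x^3,\ x),\qquad\big(x^3,\ (x+1)^3(x^2+x+1),\ x^2+x\big).\]
Then $A_1A_2(A_1+A_2)=D^3B$ with $B$ square-free of degree $3n+1$. The curve
$C:w^3=B$ has genus $3n$ and one point $P$ at infinity, and
$\mathrm{div}(dx/w^2)=(6n-2)P$. Let $\zeta$ be a primitive cube root of unity, and put
\[g_i=A_2+\zeta A_1+\zeta^iDw\quad(i=0,1,2),\qquad g_*=A_2+\zeta^2A_1.\]
These functions have poles of order $6n+3$ at $P$. We have $g_0g_1g_2=g_*^3$, and no two of $g_0,g_1,g_2$
have a common zero. Let $\theta$ be a non-zero constant multiple of $g_1dx/w^2$. For
$\tau\in k(C)\setminus k(C)^2$, consider
\[z^2=\frac{d\tau}{\theta}Z^3+\tau\Big(1+Z+\frac{g_*}{g_1}Z^2+\frac{g_0}{g_1}Z^3\Big)^2.\]
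Any other $\tau$ has the form $u^2\tau+u_1^2$ and gives the same curve. So at each point we may take $\tau=t$.

At a point other than $P$, write $v(g_i)=3n_i$. Substituting $Z=t^{n_1}y/x_1^2$ gives
\[x_0x_1=t^{n_0}y,\qquad
z^2=u_1y^3+t\,(x_1^3+t^{n_1}x_1y+u_2t^{n_2}x_0y+u_3x_0^3)^2\]
with units $u_i$. This model is regular except for an $A_{n_0-1}$ point at the vertex, so it has type $(n_0,n_0)$.
The numbers $n_0$ add up to $2n+1$.

At $P$, the function $\mu=dt/\theta$ has order $5$, so $\mu=\mu_0^2+t\mu_1^2$ with
$v(\mu_1)=2$. Put $a=1+g_*/g_1$ and $b=1+g_0/g_1$. Each of $a$, $b$ and $a+b$ has order $2$. Choose the
constant in $\theta$ so that $v(\mu_1+a+b)\ge3$. With $Z=1+tX$, the right side is, modulo
squares,
\[t\mu XZ^2+t\,(t^3X^3+\mu_1Z+aZ^2+bZ^3)^2=t^6\big(uX(1+tX)^2+tS(X)^2\big).\]
Here $u$ is a unit, and $S\in\cO[X]$ is a cubic whose leading coefficient is a unit. After
removing $t^6$, the fibre is integral and is smooth for $X\ne\infty$, and the surface is regular at
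$X=\infty$. So the type is $(0,0)$.

Thus $q=3n$ and $r=s=2n+1$, and \eqref{g2} gives $(K^2,\chi)=(22n-5,n)$.
\end{proof}

\section{Surfaces of general type with negative $c_2$}
From now on $f:X\to C$ is a cuspidal fibration with $q\ge2$. In the next two
statements, put $n=2g-2$ and $b=2q-2$.

\begin{Prop}\label{ineq}
We have $(n+1)K^2\ge n^2b$. If the geometric generic fibre has only one singular
point, and this point sweeps out the curve $\Gamma\subset X$, then
\[(n+1)K^2\ge n^2b+n(n+2)\frac{K\cdot\Gamma}{F\cdot\Gamma}.\]
\end{Prop}
\begin{proof}
Choose a cover $C'\to C$, of degree $D$, over which the generic fibre has
normalization $\PP^1$ and the points above the singularities are rational. Let $W$ be the
minimal resolution of the normalization of $X\times_CC'$. Let $F'$ be its fibre, and $L$ the
pull-back of $K_X$, which is nef. The conductor formula gives
\[L\equiv bDF'+K_{W/C'}+\sum a_iS_i+V.\]
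Here the $S_i$ are the sections above the singularities, $a_i>0$, and $\sum a_i=2g$. The vertical divisor
$V$ is effective because the resolution is minimal.

Suppose that there are at least two $S_i$. Take a function $z$ with divisor $S_1-S_2$ on the generic fibre. The form
$dt\wedge dz/z=t\,(dt/t\wedge dz/z)$ has no pole along the fibre $t=0$. Hence $K_{W/C'}+S_1+S_2$ is
effective, and $DK^2=L^2\ge bDn$.

Suppose that there is only one, $S$. In each fibre, contract all components that miss $S$, so as to reach a
$\PP^1$-bundle. Let $\cE_j$ be the total transforms of the exceptional curves. Then
\[L\equiv nS+(bD+S^2)F'+G,\qquad G=V+\sum\cE_j.\]
Let $G_c$ be the part of $G$ in a fibre $F'_c$. The divisor $G_c-(G_c\cdot S)F'_c$ is
exceptional, so it equals $-\sum(L\cdot\cE_j)\cE_j$, summed over that fibre. Since $F_c'-\cE_j$ is effective,
$L\cdot\cE_j\le n$. Therefore $(n+1)G_c\ge(G_c\cdot S)F'_c$, and so
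\[L^2\ge nL\cdot S+n(bD+S^2)+\frac n{n+1}\,G\cdot S.\]
Now substitute $G\cdot S=L\cdot S-(n+1)S^2-bD$ and
$L\cdot S=D\,(K\cdot\Gamma)/(F\cdot\Gamma)\ge0$.
\end{proof}

For $p\ge5$, put $\lambda_p=(3p+1)(p-3)/p$. Noether's formula and \eqref{c2} give
\begin{equation}\label{defect}
\delta_p=\frac p3\Big(K^2-\lambda_p(q-1)+\frac{\lambda_pr}4\Big).
\end{equation}

\begin{Cor}\label{bound}
Let $p\ge5$. Either $g=(p-1)/2$ and $\delta_p\ge p\lambda_pr/12$, or $g\ge p-1$ and
$\delta_p>pK^2/12>p\lambda_p/12$.
\end{Cor}
\begin{proof}
If $g\ge p-1$, then $K^2>(n-1)b\ge(4p-10)(q-1)>\frac43\lambda_p(q-1)$, and \eqref{defect} applies.

If $g=(p-1)/2$, there is one singular point, and $F\cdot\Gamma=p$ by \cite[\S2.1]{Gu}. As in
\cite[\S4]{Gu}, we combine adjunction, $K\cdot\Gamma+\Gamma^2\ge b$, with the Hodge index
inequality $(n\Gamma-pK)^2\le0$. This gives $3n(p-1)K\cdot\Gamma\ge n^2b+p^2K^2$. Inserting
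it in Proposition~\ref{ineq} yields $K^2\ge\lambda_p(q-1)$.
\end{proof}

\subsection{Case $p=5$}
Curves of genus two are hyperelliptic. So Proposition~\ref{ex5} describes the pairs with
$g=2$. By Corollary~\ref{bound}, the other surfaces have $\delta_5>0$, and they give only finitely
many pairs with $\delta_5\notin\Lambda_5^0$. This proves Theorem~\ref{main} for $p=5$.

\subsection{Genus two in characteristics $2$ and $3$}
Let $g=2$ and $p\le3$. We first show that we may take $G_3=0$ in \eqref{ci}. For $p=3$, complete the square.

For $p=2$, suppose that $G_3\ne0$ on the generic fibre. Its geometric normalization is then a separable double
cover $\PP^1\to\PP^1$, which has only one branch point. Every zero of $G_3$ is a branch point,
because the curve is unibranch. So $G_3$ has a triple zero, which is rational. The equation becomes
$z^2+z=\sum_{i\le6}c_ix^i$. Rationality forces $c_5=0$ and $c_6=c_3^2$. After
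$z\mapsto z+c_3x^3$, the right side has degree at most $4$. Then the curve is not regular at
infinity, a contradiction.

At each point $c$ consider the sextic
\[P=t^{3s_c}G_6(x_0,x_1,Q/t^{s_c})=\sum c_ix_0^ix_1^{6-i}\in\cO[x_0,x_1].\]
For $p=3$ it has two triple roots \cite[\S2.2]{Gu}. So only $c_0,c_3,c_6$ can be
non-zero, and we put $w_c=v(c_3^2-c_0c_6)$. For $p=2$ the coefficient $c_3$ is a semi-invariant of
$\mathrm{GL}_2$, and it is unchanged by adding squares. We call $f$ \emph{special} if $p=2$ and $c_3=0$. If $p=2$ and $f$ is not special, we put
$w_c=2v(c_3)$.

\begin{Lem}\label{fibres}
Every fibre has $r_c\ge s_c$. If $p=3$ and $r_c-s_c\le2$, then $w_c\le3(r_c-s_c)$.
If $f$ is special, then $3r_c\ge7s_c$.
\end{Lem}
\begin{proof}
In this proof we drop the index $c$.

\emph{(a) $s=0$.} Only the case $p=3$, $w>0$ needs proof. If $P\not\equiv0\bmod t$, move the
sextuple root of its reduction to $0$. If then $v(c_0)=1$, we have $w=1$ and the fibre is reducible. In all other cases we
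can arrange $v(c_3)\ge1$ and $v(c_0)\ge2$, so $r\ge3$ by ($*$).

\emph{(b) $s>0$, and $Q$ has distinct roots modulo $t$.} We may take $Q=x_0x_1$. The fibre of the canonical model is
reducible and the vertex is $A_{s-1}$, so $r\ge s$. Modulo $t$, $P$ is a non-zero multiple of
$x_0^3x_1^3$. So $f$ is not special, and $w=0$.

In the remaining cases we may write $Q=x_0^2+\beta x_0x_1+\gamma x_1^2$ with
$\beta,\gamma\in(t)$, and with $\beta=0$ if $p=3$. In the chart $x_1=1$ we may write
\[G_6=a_0y^3+(a_1x_0+a_2)y^2+(a_3x_0+a_4)y+a_5x_0+a_6,\qquad v(a_0)=0.\]
For $p=3$, the vanishing of $c_5,c_4,c_2$ gives $a_1=a_2=a_4=0$, and
\[w=v\big(t^{4s}a_3^2-a_0^2\gamma^3-t^{3s}a_0a_6\big).\]
For $p=2$ we have $c_3=a_0\beta^3+t^sa_1\beta^2+t^{2s}a_3$.

\emph{(c) $s=1$.} By changing $y$ we may take $\beta=\gamma=0$. Consider the points with
$x_0=y=t=0$. They have embedding dimension three, so the second equation eliminates a variable.

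If $p=2$, the remaining equation involves $z$ only through $z^2$, and not in its
quadratic part. So $r\ge3$ by ($*$). If $p=3$, then $c_1=0$ gives $a_5=0$. When $v(a_6)=0$,
there are two $A_1$ points and $w=3$. Otherwise $v(a_6)=1$, and eliminating $t$ leaves the
quadratic part $x_0^2$. The point is then of type $D$ or $E$, so $r\ge4$.

\emph{(d) $s\ge2$.} Normality along $x_0=t=0$ forces $v(\gamma)=1$. If $p=3$, then $w=3$, and
the vertex \eqref{vertex} is $D_{s+1}$, where $D_3=A_3$. So $r\ge s+1$. If $p=2$,
Lemma~\ref{app} gives $r\ge s+2\min(v(\beta),s)$, and $c_3=0$ implies $3v(\beta)\ge2s$.
\end{proof}

\begin{Prop}\label{nec}
If $f$ is special, then $\delta_2\in\langle6,11,27\rangle$. Otherwise
$\delta_3\in\langle5,6,7\rangle$. If $p=3$, then $\delta_3\in\langle6,7,11\rangle$.
\end{Prop}
\begin{proof}
By \eqref{g2} and Lemma~\ref{fibres}, $j=(r-s)/2$ is a non-negative integer, and
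$\delta_2=5s+6j$. If $f$ is special, then $3j\ge2s$. So $(s,j)$ is a sum of copies of
$(0,1)$, $(1,1)$ and $(3,2)$, which proves the first claim.

Suppose that $f$ is not special. Let $\mathcal N$ be the quotient of $f_*\omega_{X/C}^3$ by the
image of $E\otimes f_*\omega_{X/C}^2$. It is a line bundle, locally generated by $z$. That image contains
$\Sym^3E$ with colength $2s$, so $\deg\mathcal N=\deg E+s$.

The sextics $t^{-3s_c}P$ define a rational section of $\Sym^6E\otimes\mathcal N^{-2}$, modulo squares if $p=2$. Its invariant
$c_3^2-c_0c_6$ (or $c_3^2$ if $p=2$) is a rational section of $(\det E)^6\otimes\mathcal N^{-4}$.
Hence $\sum w_c=2e$, where $e=\deg E+s$; in particular $e\ge0$. By \eqref{g2}, $e=2s+j-4\chi$, so
\[2\delta_3=7j+5e.\]
Thus $j\equiv e\bmod2$, and $\delta_3\in\langle5,6,7\rangle$.

The elements of $\langle5,6,7\rangle$ outside $\langle6,7,11\rangle$ are $5,10,15,16$. They
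require $(j,e)=(0,2),(0,4),(0,6),(1,5)$ respectively. For $p=3$ these are impossible, since
Lemma~\ref{fibres} gives $e\le3j$ when $j\le1$.
\end{proof}

\subsection{Case $p=3$}
If $g\ge3$, then $\delta_3\ge4\chi>0$ by Theorem~\ref{known}. So these surfaces give only
finitely many pairs with $\delta_3\notin\langle6,7,11\rangle$. Propositions~\ref{ex3} and
\ref{nec} now prove Theorem~\ref{main} for $p=3$.

\subsection{Case $p=2$, and all characteristics together}
\begin{proof}[Proof of Theorem~\ref{all}]
Take a negative pair that occurs in some characteristic and has
$\delta_2\notin\langle6,11,27\rangle$. We claim that $\delta_3\in\langle5,6,7\rangle$, unless the pair
is $(13,1)$.

If $g=2$, then $p\le5$, and $p\ne5$ because
$\Lambda_5^0\subset\langle6,11,27\rangle$. So Proposition~\ref{nec} applies.

If $g\ge3$, then $\delta_3\ge4\chi$. The gaps of $\langle5,6,7\rangle$ are $1,2,3,4,8,9$. This leaves the pairs
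$(18,1)$, $(14,1)$, $(13,1)$, $(36,2)$ and $(35,2)$. The first has $c_2=-6$, which contradicts the equality case of
Theorem~\ref{known}(2). The pairs $(14,1)$, $(36,2)$ and $(35,2)$ have
$\delta_2=18,28,29$, and these lie in $\langle6,11,27\rangle$. The claim follows.

Now $\delta_2=10\chi+\delta_3$ with $0\le\delta_3<10\chi$. The gaps of
$\langle6,11,27\rangle$ from $10$ on are
\[10,\ 13,\ 14,\ 15,\ 16,\ 19,\ 20,\ 21,\ 25,\ 26,\ 31,\ 32,\ 37,\ 43.\]
So, apart from $(13,1)$, we have $\delta_3\in\{0,5,6\}$ with $\chi=1$, or
$\delta_3\in\{0,5,6,11,12,17\}$ with $\chi=2$, or $\delta_3\in\{7,13\}$ with $\chi=3$. These are
the pairs in the table.

Conversely, those with $\delta_3\ne5$ occur by Proposition~\ref{ex3}. The other two and $(13,1)$ occur by
Proposition~\ref{spor}. The pairs with $\delta_2\in\langle6,11,27\rangle$ occur by
Proposition~\ref{ex2}.
\end{proof}

Theorem~\ref{all} and Proposition~\ref{ex2} imply Theorem~\ref{main} for $p=2$.

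\section{Case of the smallest fibre genus}
Let $p\ge7$ and $g=(p-1)/2$. The fibration need not be hyperelliptic. Saturating
$f^*\omega_C$ in $\Omega_X$ gives an exact sequence
\begin{equation}\label{sat}
0\to f^*\omega_C(\Delta)\to\Omega_X\to I_Z\otimes\omega_{X/C}(-\Delta)\to0,
\end{equation}
with $Z$ finite. By \cite[\S\S2.1, 4]{Gu}, the horizontal part of $\Delta$ is the integral curve
$\Gamma$, which is purely inseparable of degree $p$ over $C$. Moreover $k(C)\cdot k(X)^p$ is the
function field of a smooth conic over $k(C)$.

Call a fibre \emph{standard} if it is integral and contains no point of $Z$ and no singular
point of $\Gamma$. All but finitely many fibres are standard.

\begin{Lem}\label{additive}
The number $\delta_p(X)$ depends only on the formal neighbourhoods of the non-standard
fibres.
\end{Lem}
\begin{proof}
Write $\approx$ for equality up to terms determined by these neighbourhoods. Adjunction gives
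$K\cdot\Gamma+\Gamma^2\approx2q-2$. Computing $c_2$ from \eqref{sat} and from \eqref{c2} gives
$K\cdot\Gamma-\Gamma^2\approx(p+1)(2q-2)$. The Jacobian of the generic fibre is unipotent, so
a multiple of $pK-(p-3)\Gamma$ is linearly equivalent to a vertical divisor. Hence
$(pK-(p-3)\Gamma)^2\approx0$. These three relations give $K^2\approx\lambda_p(q-1)$. Apply
\eqref{defect}.
\end{proof}

\begin{Prop}\label{wild}
For every large integer $i$ there is a cuspidal fibration with the same non-standard fibres as $f$, including
their formal neighbourhoods, over a curve of genus $q+pi$.
\end{Prop}
\begin{proof}
\emph{An equation.} Choose $h\in k(C)$ with $dh\ne0$, and $x\in\cO_{X,\Gamma}$ with $x^p=h$ on
$\Gamma$. The form $dh=-d(x^p-h)$ vanishes to order exactly one along $\Gamma$, so $x^p-h$ vanishes
to order two. This function lies in the function field of the conic. So the inseparable map to the conic has
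ramification index one and residue degree $p$ at $\Gamma$, and the image of $\Gamma$ is a rational
point. Let $u$ be a coordinate on the conic that vanishes there. Then $k(X)=k(C)(u,x)$, with
\[x^p=h+u^2\psi(u),\qquad\psi\in k(C)(u),\quad\psi_0:=\psi(0)\ne0,\infty.\]

\emph{The cover.} Let $T\subset C$ be a set of $n\ge1$ points that contains the support of
$\mathrm{div}(\psi_0dh)$ and the images of the non-standard fibres. For $c\in T$, choose a large integer
$e_c$ with
\[e_c\equiv1\bmod p,\qquad e_c\equiv\ord_c(\psi_0dh)\bmod2.\]
The sum $\sum e_c$ can be any large even number congruent to $n$ modulo $p$. Take it to be
$(p+1)(n+pl)$, with $l$ any large integer. Since $\mathrm{Pic}^0(C)$ is divisible, there is
$\varphi\in k(C)$ with zero divisor $\sum e_cc$ and with all pole orders divisible by $p+1$. Define $C'$ by
\[\theta^p(1+\theta)=\varphi.\]
This cover is \'etale outside $T$. Over $c\in T$, write $e=e_c$ and $\varphi=t^e$. There is one unramified point, where
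$\theta=-1$. There is also one point of index $p$, with a parameter $\tau$ such that $\theta=\tau^e$ and
$t=\tau^p(1+\tau^e)^{1/e}$.

If $C'$ were disconnected, the equation would therefore have a root $\theta\in k(C)$. This root
would have no zero, since $p\nmid e_c$, and so it would be constant, which is absurd. Hurwitz's formula now gives
\[g(C')=q+p\Big(q-1+n+\frac{p+1}2\,l\Big).\]
Letting $n$ run over $(p+1)/2$ consecutive values, we obtain every large $i$.

\emph{The new fibres.} Take the relatively minimal model over $C'$. It remains to show that the
fibre at a point of index $p$ is standard. There $\ord_\tau dh=pa$, where
$a=\ord_cdh+1+(e-1)/p$. So $h=h_1^p+\tau^{pa}\tau_1$ with $\tau_1$ a parameter. By our parity
condition, $b=p(a-\ord_c\psi_0)/2$ is an integer, and it tends to infinity with $e$.

Put $x=h_1+\tau^aX$ and $u=\tau^bU$. The orders of the coefficients of $\psi$ do not depend on $e$. So for large
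$e$ the equation becomes
\[\tau_1=X^p-\varepsilon U^2,\]
where $\varepsilon$ is congruent to a non-zero constant modulo $\tau$. This is an open part of a
regular model, and its fibre has a cusp of $\delta$-invariant $g$.

The closure of this curve maps to a component $D$ of the minimal model with $p_a(D)\ge g$. Since $K\cdot D\le2g-2$, adjunction gives
$D^2\ge0$. Hence $D=F$ and $p_a(D)=g$. So $F$ has no other singularity, and the contraction is an
isomorphism near the cusp. There $d\tau_1=-U(2\varepsilon\,dU+U\,d\varepsilon)$. So $\Gamma=\{U=0\}$
is smooth, and $Z$ misses the fibre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $p\ge7$]
Part (1) follows from Corollary~\ref{bound}. So does the second half of (4), since $r=0$ implies that $4$ divides
$c_2$, and hence $\delta_p$. The first half of (4) is Proposition~\ref{ex5}.

Let $\Lambda_p$ be the set of values of $\delta_p$ on cuspidal fibrations with $g=(p-1)/2$ and
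$q\ge2$. It contains $\Lambda_p^0$. By (4), it suffices to prove (2) on each of the finitely many lines
$\delta_p=\delta$ with $0\le\delta<p^4$.

If $\delta\notin\Lambda_p$, a surface on this line has $g\ge p-1$, so $K^2<12\delta/p$. Suppose that
$\delta\in\Lambda_p$. As $\gcd(N,4p)=1$, the pairs on the line correspond to the values of $c_2$ in one
class modulo $4p$. By Lemma~\ref{additive}, Proposition~\ref{wild} and \eqref{c2}, all sufficiently
negative values in this class occur.
\end{proof}

\section{Appendix}
Let $p=2$ and $s\ge2$. Take $\beta,\gamma\in\cO$ with $v(\beta)\ge1$ and $v(\gamma)=1$, and a unit
$U\in\cO[[x,u]]$ with only monomials of even degree. Put
\[\Phi=x^2+\beta xu+\gamma u^2+t^sU,\qquad n=s+2\min(v(\beta),s).\]

\begin{Lem}\label{app}
If $\Phi=0$ is a rational double point, its minimal resolution has at least $n$ exceptional curves. If
$s=3$ and $v(\beta)=2$, it is a rational double point with exactly seven.
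\end{Lem}
\begin{proof}
Consider points $(x,u)\in\cO^2$ with $v(x)\ge\lceil s/2\rceil$ and $v(u)\ge\lfloor s/2\rfloor$.
The derivative $U_x$ is divisible by $u$, and $U_u$ is divisible by $x$. So at such points
$v(\Phi_x)\ge\lfloor n/2\rfloor$ and $v(\Phi_u)\ge\lceil n/2\rceil$.

Start from $(0,0)$. As long as $i=v(\Phi)<n$, add $at^{i/2}$ to $x$ or $at^{(i-1)/2}$ to $u$, according to the parity of $i$. For a root
$a\in k$ of a suitable quadratic equation, this increases $i$. Translating to the final point, we get
\[\Phi=x^2+\beta xu+\gamma u^2+\lambda x+\mu u+\nu+t^2\Psi,\qquad\Psi\in(x,u)^2,\]
with $v(\lambda)\ge\lfloor n/2\rfloor$, $v(\mu)\ge\lceil n/2\rceil$ and $v(\nu)\ge n$.

If $n\ge4$, the tangent cone is $x^2$, so blowing up the origin gives one exceptional line. In the chart $x=ux'$, $t=ut'$,
the origin is an $A_1$ point. In the chart $x=tx'$, $u=tu'$, the equation has the same form, with $n-2$ in place of $n$. Each
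such step accounts for two curves, and we arrive at $n=3$ or $n=2$.

For $n=3$, ($*$) gives three more curves. For $n=2$, the singular points on the line $x=t=0$ are the zeros of
$(\gamma u^2+\mu u)/t$. There are two of them, or one that is not $A_1$. Either way we get two more curves.

If $s=3$ and $v(\beta)=2$, the translation in $u$ has order $1$, so $v(\lambda)=3$. After two steps
$v(\lambda)=1$. Give $x,t,u$ the weights $2,2,1$. The leading part of the equation is
$x^2+atx+a'tu^2$ with $aa'\ne0$, so the point is $A_3$. The only other singular points are the two $A_1$
points, and the total is $2+2+3=7$.
\end{proof}

\begin{thebibliography}{CFHR}
\bibitem[CFHR]{CFHR} F. Catanese, M. Franciosi, K. Hulek, M. Reid, \emph{Embeddings of curves and
surfaces}, Nagoya Math. J. 154 (1999), 185--220.
\bibitem[CP]{CP} F. Catanese, R. Pignatelli, \emph{Fibrations of low genus, I}, Ann. Sci. \'Ecole
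Norm. Sup. 39 (2006), 1011--1049.
\bibitem[FP]{FP} J. Fresnel, M. van der Put, \emph{Rigid analytic geometry and its applications},
Birkh\"auser, 2004.
\bibitem[Gu]{Gu} Y. Gu, \emph{On algebraic surfaces of general type with negative $c_2$}, Compos.
Math. 152 (2016); arXiv:1412.0256.
\bibitem[GSZ]{GSZ} Y. Gu, X. Sun, M. Zhou, \emph{Slope inequalities and a Miyaoka--Yau type
inequality}, J. Eur. Math. Soc. 25 (2023), 611--632; arXiv:1903.04158.
\bibitem[HS]{HS} D. Harbater, K. Stevenson, \emph{Patching and thickening problems}, J. Algebra 212
(1999), 272--304.
\bibitem[Ho]{Ho} E. Horikawa, \emph{On algebraic surfaces with pencils of curves of genus two}, in:
Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 79--90.
\bibitem[Kh]{Kh} A. G. Khovanskii, \emph{Newton polyhedra and toroidal varieties}, Funct. Anal.
Appl. 11 (1977), 289--296.
\bibitem[Li]{Li} C. Liedtke, \emph{Uniruled surfaces of general type}, Math. Z. 259 (2008), 775--797.
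\bibitem[Ra]{Ra} M. Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique
$p>0$}, in: C. P. Ramanujam, a tribute, Springer, 1978, 273--278.
\bibitem[SGA1]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture
Notes in Math. 224, Springer, 1971.
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Geography for surfaces of general type in positive
characteristic}, Invent. Math. 106 (1991), 263--274.
\bibitem[St]{St} K.-O. St\"ohr, \emph{On Bertini's theorem in characteristic $p$ for families of
canonical curves in $\PP^{(p-3)/2}$}, Proc. London Math. Soc. 89 (2004), 291--316.
\bibitem[Ur]{Ur} G. Urz\'ua, \emph{Chern slopes of surfaces of general type in positive
characteristic}, Duke Math. J. 166 (2017); arXiv:1509.05260 (with R. Codorniu).
\bibitem[Wa]{Wa} Y. Wakabayashi, \emph{Moduli of Tango structures and dormant Miura opers},
arXiv:1709.04241.
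\end{thebibliography}
\end{document}
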